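\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}

\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\abs}[1]{|#1|}
\newcommand{\Norm}[2]{\|#1\|_{#2}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\glob}{\operatorname{glob}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title[The two-weight Hilbert transform by Green's formula]
{The two-weight inequality for\\ the Hilbert transform by Green's formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of the characterization, by testing and $A_2$ conditions, of the pairs of Radon measures for which the Hilbert transform satisfies the two-weight $L^2$ inequality. Common point masses are allowed. The main step shows that the norm of a weighted Cauchy matrix is controlled by the action of the matrix and its adjoint on the kernels $1/(x-z)$. It rests on a pointwise identity for Poisson averages and one application of Green's formula. The proof uses no random grids, Haar expansions, stopping times, energy estimates or two-weight theory of the Poisson integral.
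\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Given positive Radon measures $\sigma$ and $w$ on $\R$, the two-weight problem asks when the Hilbert transform
\begin{equation*}
  H(f\ud\sigma)(x)=\int_\R\frac{f(y)}{x-y}\ud\sigma(y),\qquad x\notin\operatorname{spt}f,
\end{equation*}
is bounded from $L^2(\sigma)$ to $L^2(w)$. Cotlar and Sadosky \cite{CS} found an answer of Helson--Szeg\H{o} type. Nazarov, Treil and Volberg conjectured one in terms of testing on intervals, and proved it under side conditions \cite{NTV:Hilbert,Volberg}, later weakened in \cite{LSU}. For measures without common point masses, the conjecture was settled by Lacey, Sawyer, Shen and Uriarte-Tuero \cite{LSSU} and Lacey \cite{Lacey}. Hyt\"onen \cite{Hyt} then treated arbitrary measures.

This paper gives a short and self-contained proof of Hyt\"onen's theorem. We write $\Norm{\cdot}{\sigma}$ and $\Norm{\cdot}{w}$ for the two $L^2$ norms and $c_I$ for the centre of an interval $I$. All implied constants are absolute. The operator $H$ has the same meaning as in \cite{Hyt}, which is recalled in Section~\ref{ss:meaning}.

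\begin{theorem}[Hyt\"onen \cite{Hyt}]\label{thm:main}
For any Radon measures $\sigma$ and $w$ on $\R$, the following are equivalent.
\begin{enumerate}
\item For all $f\in L^2(\sigma)$, we have $\Norm{H(f\ud\sigma)}{w}\leq C\Norm{f}{\sigma}$.
\item For all bounded intervals $I$,
\begin{equation}\label{eq:global}
  \Norm{H(1_I\ud\sigma)}{w}\leq\mathcal H_{\glob}\sigma(I)^{1/2},\qquad
  \Norm{H(1_I\ud w)}{\sigma}\leq\mathcal H_{\glob}^*w(I)^{1/2}.
\end{equation}
\item For all bounded intervals $I$,
\begin{gather}
  \Norm{1_IH(1_I\ud\sigma)}{w}\leq\mathcal H\sigma(I)^{1/2},\qquad
  \Norm{1_IH(1_I\ud w)}{\sigma}\leq\mathcal H^*w(I)^{1/2},\label{eq:local}\\
  \sigma(I)\int_{I^c}\frac{\ud w(x)}{(x-c_I)^2}\leq([\sigma,w]_{A_2}^*)^2,\qquad
  w(I)\int_{I^c}\frac{\ud\sigma(x)}{(x-c_I)^2}\leq([w,\sigma]_{A_2}^*)^2.\label{eq:A2}
\end{gather}
\end{enumerate}
The least admissible constants are related by
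\begin{equation*}
  C\eqsim\mathcal H_{\glob}+\mathcal H_{\glob}^*
  \eqsim\mathcal H+\mathcal H^*+[\sigma,w]_{A_2}^*+[w,\sigma]_{A_2}^*.
\end{equation*}
\end{theorem}

The existing proof is spread over \cite{Hyt,Lacey,LSSU} and collected in Lacey's primer \cite{Primer}; see \cite{LSSW} for a recent account of the subject. It begins with Haar expansions in a random dyadic grid and a reduction to good intervals. A stopping time construction then splits the main term into a global and a local part. The global part requires a two-weight inequality for the Poisson integral. The local part leads to the so-called stopping form, which is estimated by Lacey's recursive size lemma. We use none of these steps. Hardy's inequality reduces Theorem~\ref{thm:main} to the following statement about finite matrices, which we prove directly.

Let $x_1,\dots,x_n$ be distinct real numbers carrying masses $\sigma_j,w_j\geq0$. For $f\in\C^n$ and $z$ in the upper half-plane $\C_+$, put
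\begin{equation*}
  \Norm{f}{\sigma}^2:=\sum_j\abs{f_j}^2\sigma_j,\qquad
  (T_\sigma f)_j:=\sum_{k:k\neq j}\frac{f_k\sigma_k}{x_j-x_k},\qquad
  \kappa_z:=\Big(\frac1{x_j-z}\Big)_{j=1}^n,
\end{equation*}
and define $\Norm{f}{w}$ and $T_w$ likewise. We also write $T(f,g):=\sum_j(T_\sigma f)_jg_jw_j$.

\begin{theorem}\label{thm:matrix}
Suppose that
\begin{equation}\label{eq:kernelTest}
  \Norm{T_\sigma\kappa_z}{w}\leq\mathcal K\Norm{\kappa_z}{\sigma},\qquad
  \Norm{T_w\kappa_z}{\sigma}\leq\mathcal K\Norm{\kappa_z}{w}\qquad\forall\,z\in\C_+.
\end{equation}
Then $\abs{T(f,g)}\lesssim\mathcal K\Norm{f}{\sigma}\Norm{g}{w}$ for all $f,g\in\R^n$.
\end{theorem}

The proof is motivated by the following observation. In the dyadic argument, one forms a paraproduct by replacing $f$ with its average over an interval. Since the derivative of the Hilbert kernel behaves like a Poisson kernel, the error is essentially a Poisson integral of $f$ minus this average, and this error is the source of the difficulties. We use instead the \emph{Poisson average} $P(f\ud\sigma)(z)/P(\mathrm d\sigma)(z)$, for which that Poisson integral vanishes. The outcome is an exact identity with four terms (Lemma~\ref{lem:identity}). Two of them are estimated by Cauchy--Schwarz. The other two are paraproducts, and \eqref{eq:kernelTest} supplies the Carleson conditions that they need. These estimates hold outside a family of discs tangent to $\R$ at the common point masses. The discs turn out to be disjoint, and their contribution is controlled by a positive matrix.

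The closest earlier works in method are those that treat weighted estimates for the Hilbert transform by harmonic extension and Green's formula. Nazarov and Treil \cite{NT} and Petermichl and Wittwer \cite{PW} did this for one weight. Sufficient conditions for two weights in terms of harmonic extensions were given by Treil, Volberg and Zheng \cite{TVZ}, and in terms of Green potentials by Nazarov, Treil and Volberg in the arXiv version of \cite{NTV:Haar}. Treil \cite{Treil} proved the reproducing kernel thesis for Hankel operators in a similar spirit. Our estimate \eqref{eq:embedding} for the paraproducts is the standard Bellman function proof of the Carleson embedding theorem, as in \cite{NTV:Haar}, a relative of Uchiyama's lemma. The use of Muckenhoupt's Hardy inequality \cite{Muck} for separated supports follows \cite{Hyt,LSU}, and the proof of Lemma~\ref{lem:positive} is modelled on an argument of Montgomery and Vaughan \cite{MV}. As far as we know, the identity of Lemma~\ref{lem:identity}, its combination with Lemma~\ref{lem:variance}, and the treatment of common point masses by tangent discs are new. Apart from the maximal theorem, Green's formula and similar textbook facts, everything that we use is proved below.

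\section{Set-up and the easy implications}

\subsection{Meaning of the operator}\label{ss:meaning}

We adopt the framework of \cite[Section~2.1]{Hyt}. Fix a system $\mathscr D$ of half-open dyadic intervals, and let $\mathscr F$ be the real linear span of their indicators. This space is dense in $L^2(\sigma)$ and in $L^2(w)$. A Hilbert transform is any bilinear form $B:\mathscr F\times\mathscr F\to\R$ such that
\begin{equation}\label{eq:kernel}
  B(f,g)=\iint\frac{f(y)g(x)}{x-y}\ud\sigma(y)\ud w(x)
\end{equation}
when $f$ and $g$ are supported on disjoint intervals of $\mathscr D$, and hence, by linearity, whenever $fg\equiv0$. Condition (1) of Theorem~\ref{thm:main} means that $\abs{B(f,g)}\leq C\Norm f\sigma\Norm gw$ for $f,g\in\mathscr F$. The first inequalities in \eqref{eq:global} and \eqref{eq:local} mean that
\begin{equation*}
  \abs{B(1_I,g)}\leq\mathcal H_{\glob}\sigma(I)^{1/2}\Norm gw,\qquad
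  \abs{B(1_I,1_Ig)}\leq\mathcal H\sigma(I)^{1/2}\Norm gw
\end{equation*}
for all $g\in\mathscr F$ and all intervals $I$ with $1_I\in\mathscr F$. The second inequalities are the same conditions for the form $(g,f)\mapsto-B(f,g)$, which is a Hilbert transform for the pair $(w,\sigma)$. When needed, $B$ is extended bilinearly to complex functions.

\subsection{Necessity of the conditions}

Clearly $\mathcal H\leq\mathcal H_{\glob}\leq C$ and $\mathcal H^*\leq\mathcal H^*_{\glob}\leq C$. The $A_2$ conditions follow, as in \cite[Section~2.2]{Hyt}, from the constant sign of the kernel on each side of an interval.

\begin{lemma}
We have $[\sigma,w]_{A_2}^*\leq3\mathcal H_{\glob}$ and $[w,\sigma]_{A_2}^*\leq3\mathcal H_{\glob}^*$.
\end{lemma}

\begin{proof}
Let $I'\subseteq I$ be a compact interval and $K\subseteq I^c$ a compact set. Let $J$ and $K'$ be the unions of the dyadic intervals of length $\delta$ that meet $I'$ and $K$, respectively. For small $\delta$, the interval $J$ lies in $2I$ and has positive distance from $K'$. The function $h(x):=\int_J(x-y)^{-1}\ud\sigma(y)$ is then bounded on $K'$, so \eqref{eq:kernel} and density give $\int_{K'}h^2\ud w\leq\mathcal H_{\glob}^2\sigma(J)$. For fixed $x\in K$, the difference $x-y$ has constant sign for $y\in J$, and $\abs{x-y}\leq3\abs{x-c_I}$. Thus $\abs{h(x)}\geq\sigma(J)/(3\abs{x-c_I})$, and
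\begin{equation*}
  \sigma(I')\int_K\frac{\ud w(x)}{(x-c_I)^2}\leq\sigma(J)\int_K\frac{\ud w(x)}{(x-c_I)^2}\leq9\mathcal H_{\glob}^2.
\end{equation*}
Let $I'$ exhaust $I$ and $K$ exhaust $I^c$. The second bound is symmetric.
\end{proof}

It remains to assume \eqref{eq:local} and \eqref{eq:A2} and to prove that
\begin{equation}\label{eq:goal}
  \abs{B(f,g)}\lesssim\mathcal M\Norm f\sigma\Norm gw\qquad\forall\,f,g\in\mathscr F,
\end{equation}
where
\begin{equation*}
  \mathcal M:=\mathcal H+\mathcal H^*+\mathcal A,\qquad
  \mathcal A:=[\sigma,w]_{A_2}^*+[w,\sigma]_{A_2}^*.
\end{equation*}

\section{Hardy's inequality; reduction to a finite matrix}

In this section we deduce \eqref{eq:goal} from Theorem~\ref{thm:matrix}.

\subsection{A positive kernel estimate}

The $A_2$ conditions are used only through the following form of Muckenhoupt's inequality \cite{Muck}.

\begin{lemma}\label{lem:Hardy}
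For every $c\in\R$ and all measurable $f,g\geq0$,
\begin{equation*}
  \iint_{x\neq y}\frac{f(y)g(x)}{\abs{x-c}+\abs{y-c}}\ud\sigma(y)\ud w(x)\lesssim\mathcal A\Norm f\sigma\Norm gw.
\end{equation*}
\end{lemma}

\begin{proof}
The line $x+y=2c$ is null for $\sigma\times w$ for all but countably many $c$, and by Fatou's lemma it suffices to consider such $c$. Translate so that $c=0$. By symmetry, we may then restrict the integral to $\abs y<\abs x$, where the kernel is at most $1/\abs x$. Put $I_y:=[-\abs y,\abs y]$. Expanding the square and using \eqref{eq:A2}, which extends to $I_0=\{0\}$ by a limit, we get
\begin{align*}
  \int\Big(\int_{\abs y<\abs x}f\ud\sigma\Big)^2\frac{\ud w(x)}{x^2}
  &\leq2\int f(y)\Big(\int_{I_y}f\ud\sigma\Big)\Big(\int_{I_y^c}\frac{\ud w(x)}{x^2}\Big)\ud\sigma(y)\\
  &\leq2\mathcal A^2\int f\,Mf\ud\sigma,
\end{align*}
where $Mf(y)$ is the supremum of the $\sigma$-averages of $f$ over the intervals $[-\rho,\rho]$ that contain $y$. These intervals are nested, so $\Norm{Mf}\sigma\leq2\Norm f\sigma$ by the maximal theorem. Cauchy--Schwarz finishes the proof.
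\end{proof}

If $c$ lies between $x$ and $y$, the kernel of the lemma equals $1/\abs{x-y}$. Taking for $c$ the two end-points of an interval $J$ with $1_J\in\mathscr F$, we obtain a bound for $B(1_J,1_{J^c}g)$. Together with \eqref{eq:local}, this gives
\begin{equation}\label{eq:globalAgain}
  \abs{B(1_J,g)}\lesssim\mathcal M\sigma(J)^{1/2}\Norm gw\qquad\forall\,g\in\mathscr F.
\end{equation}

\subsection{Comparison with a Cauchy matrix}

Fix consecutive intervals $I_1,\dots,I_n\in\mathscr D$ of a common length $\delta$, and let $c_0$ be one of their end-points. Put
\begin{equation}\label{eq:data}
  x_j:=c_{I_j},\qquad\sigma_j:=\sigma(I_j),\qquad w_j:=w(I_j).
\end{equation}
We identify $f\in\C^n$ with the step function $\sum_jf_j1_{I_j}$. The two meanings of $\Norm f\sigma$ then agree, and so do those of $\Norm fw$.

\begin{lemma}\label{lem:compare}
For $f,g\in\C^n$, we have $\abs{B(f,g)-T(f,g)}\lesssim\mathcal M\Norm f\sigma\Norm gw$.
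\end{lemma}

\begin{proof}
Since $\abs{B(1_{I_j},1_{I_j})}\leq\mathcal H(\sigma_jw_j)^{1/2}$, the diagonal terms of $B(f,g)$ contribute at most $\mathcal H\Norm f\sigma\Norm gw$. For the others we use \eqref{eq:kernel}. Let $x\in I_j$ and $y\in I_k$ with $j\neq k$. Then $x-y$ differs from $x_j-x_k$ by at most $\delta\leq\abs{x_j-x_k}$, so that
\begin{equation*}
  e(x,y):=\Big|\frac1{x-y}-\frac1{x_j-x_k}\Big|
  \leq\frac1{\abs{x-y}}\min\Big(1,\frac{2\delta}{\abs{x-y}}\Big).
\end{equation*}
Let $\nu\geq0$ be the least integer with $\abs{x-y}<2^{\nu+1}\delta$. The minimum above is at most $2^{1-\nu}$, and the closed segment from $x$ to $y$ contains a point $c\in c_0+2^\nu\delta\Z$. Therefore, with $J_{\nu,c}:=(c-2^{\nu+1}\delta,c+2^{\nu+1}\delta)$,
\begin{equation*}
  e(x,y)\leq\sum_{\nu=0}^\infty2^{1-\nu}\sum_{c\in c_0+2^\nu\delta\Z}
  \frac{1_{J_{\nu,c}}(x)1_{J_{\nu,c}}(y)}{\abs{x-c}+\abs{y-c}}.
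\end{equation*}
Apply Lemma~\ref{lem:Hardy} to each term. For fixed $\nu$, the intervals $J_{\nu,c}$ overlap at most four times, so we can sum over $c$ by Cauchy--Schwarz, and then over $\nu$.
\end{proof}

\subsection{From intervals to Cauchy kernels}

\begin{lemma}\label{lem:kernels}
For $z\in\C_+$ and $g\in\mathscr F$, we have $\abs{B(\kappa_z,g)}\lesssim\mathcal M\Norm{\kappa_z}\sigma\Norm gw$.
\end{lemma}

\begin{proof}
Choose $c\in c_0+\delta\Z$ with $\abs{c-\Re z}\leq\delta/2$. The points $c$ and $c\pm2^\nu\delta$, $\nu\geq0$, cut $\R$ into half-open intervals $L$. Consider one that contains some $x_j$, and let $\rho:=\min\{\abs{x_j-z}:x_j\in L\}$. If $L$ contains more than one $x_j$, then its distance from $c$ is $\abs L$, and hence $\rho\geq\abs L$. In every case, therefore, the numbers $1/(x_j-z)$ with $x_j\in L$ have moduli between $1/(2\rho)$ and $1/\rho$, and total variation at most $1/\rho$. By summation by parts, $1_L\kappa_z$ is a linear combination of indicators of subintervals of $L':=L\cap\bigcup_jI_j$, and the moduli of the coefficients have sum at most $2/\rho$. So \eqref{eq:globalAgain} gives
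\begin{equation}\label{eq:onePiece}
  \abs{B(1_L\kappa_z,g)}\lesssim\mathcal M\rho^{-1}\sigma(L')^{1/2}\Norm gw
  \lesssim\mathcal M\Norm{1_L\kappa_z}\sigma\Norm gw\qquad\forall\,g\in\mathscr F.
\end{equation}

Let $L^*$ be the union of $L$ and its two neighbours, and split
\begin{equation*}
  B(\kappa_z,g)=\sum_LB(1_L\kappa_z,1_{L^*}g)+\sum_LB(1_L\kappa_z,1_{\R\setminus L^*}g).
\end{equation*}
The first sum has the required bound by \eqref{eq:onePiece}, Cauchy--Schwarz and the bounded overlap of the $L^*$. If $y\in L$ and $x\notin L^*$, then either $c$ lies between $x$ and $y$, or one of $\abs{x-c}$ and $\abs{y-c}$ is at least twice the other. In both cases $3\abs{x-y}\geq\abs{x-c}+\abs{y-c}$, so the second sum is estimated by \eqref{eq:kernel} and Lemma~\ref{lem:Hardy}.
\end{proof}

\begin{proposition}\label{prop:reduction}
Theorem~\ref{thm:matrix} implies \eqref{eq:goal}.
\end{proposition}

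\begin{proof}
Given $f,g\in\mathscr F$, choose $I_1,\dots,I_n$ so that both functions are linear combinations of the $1_{I_j}$. By Lemmas~\ref{lem:compare} and~\ref{lem:kernels} and symmetry, the data \eqref{eq:data} satisfy \eqref{eq:kernelTest} with $\mathcal K\lesssim\mathcal M$. Theorem~\ref{thm:matrix} bounds $T(f,g)$, and Lemma~\ref{lem:compare} transfers the bound to $B(f,g)$.
\end{proof}

\section{Poisson averages and a differential inequality}\label{sec:core}

The rest of the paper proves Theorem~\ref{thm:matrix}. We may assume that neither $(\sigma_j)$ nor $(w_j)$ vanishes identically, and that $\mathcal K>0$. Replacing $w_j$ by $w_j/\mathcal K^2$, we normalize
\begin{equation*}
  \mathcal K=1.
\end{equation*}
The vectors $f,g\in\R^n$ are fixed.

\subsection{Passage to the half-plane}

Write $t:=\Im z$, let $m$ be area measure, and put $\nabla^\perp:=(\partial_2,-\partial_1)$. Define real harmonic functions $P_j$ and $Q_j$ on $\C_+$ by
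\begin{equation*}
  \frac1{x_j-z}=Q_j+iP_j,\qquad\text{so that}\qquad
  P_j=\frac t{\abs{z-x_j}^2},\quad\nabla Q_j=\nabla^\perp P_j,\quad\abs{\nabla P_j}=\frac{P_j}t.
\end{equation*}
With $S_j:=\sigma_jP_j$ and $W_j:=w_jP_j$, the Poisson integrals of our data are
\begin{equation*}
  S:=\sum_jS_j,\qquad W:=\sum_jW_j,\qquad F:=\sum_jf_jS_j,\qquad G:=\sum_jg_jW_j.
\end{equation*}
A tilde denotes the same sum with $Q_j$ in place of $P_j$. Thus $\nabla\tilde S=\nabla^\perp S$, and likewise for $W$ and $F$. The Poisson averages of $f$ and $g$ are
\begin{equation*}
  a:=F/S,\qquad b:=G/W.
\end{equation*}
We measure their size by $\Phi:=F^2/S+G^2/W$. By Cauchy--Schwarz, we have $\Phi\leq\sum_j(f_j^2\sigma_j+g_j^2w_j)P_j$, and hence
\begin{equation}\label{eq:lines}
  \int_\R\Phi(x+it)\ud x\leq\pi\big(\Norm f\sigma^2+\Norm gw^2\big)\qquad\forall\,t>0.
\end{equation}

We start from the classical Littlewood--Paley formula.

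\begin{lemma}\label{lem:LP}
We have the absolutely convergent representation
\begin{equation*}
  T(f,g)=-\frac2\pi\int_{\C_+}\nabla\tilde F\cdot\nabla G\;t\ud m.
\end{equation*}
\end{lemma}

\begin{proof}
The function $\nabla Q_k\cdot\nabla P_j=\Im[(z-x_j)^{-2}(\bar z-x_k)^{-2}]$ vanishes if $j=k$. If $d:=x_k-x_j\neq0$, the bracket is integrable against $t\ud m$, and computing the horizontal integral by residues gives
\begin{equation*}
  \int_{\C_+}\frac{t\ud m}{(z-x_j)^2(\bar z-x_k)^2}
  =\int_0^\infty\frac{-4\pi i\,t\ud t}{(d+2it)^3}=\frac{\pi i}{2d}.\qedhere
\end{equation*}
\end{proof}

Our aim is to dominate $\nabla\tilde F\cdot\nabla G$ by the Laplacian of a function of size $\Phi$. We shall do this on the open set
\begin{equation*}
  \Omega:=\{z\in\C_+:r_jP_j(z)<2\text{ for all }j\},\qquad r_j:=(\sigma_jw_j)^{1/2},
\end{equation*}
which is all of $\C_+$ if no point $x_j$ carries both masses.

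\subsection{Consequences of the testing conditions}

Define
\begin{alignat*}{3}
  h_j&:=\sum_{k:k\neq j}\frac{\sigma_k}{x_k-x_j},\qquad&
  \beta_j&:=h_j+\sigma_jQ_j,\qquad&
  \beta&:=\frac1W\sum_jW_j\beta_j,\\
  h_j^*&:=\sum_{k:k\neq j}\frac{w_k}{x_k-x_j},\qquad&
  \alpha_j&:=h_j^*+w_jQ_j,\qquad&
  \alpha&:=\frac1S\sum_jS_j\alpha_j.
\end{alignat*}
Up to a correction for common point masses, $\beta$ and $\alpha$ are the Poisson averages of $-T_\sigma1$ and $-T_w1$. The partial fraction expansion
\begin{equation}\label{eq:fractions}
  \frac1{(x_k-z)(x_j-z)}=\frac1{x_k-x_j}\Big(\frac1{x_j-z}-\frac1{x_k-z}\Big),\qquad j\neq k,
\end{equation}
gives
\begin{equation*}
  (x_j-z)(T_\sigma\kappa_z)_j=\sum_{k:k\neq j}\Big(\frac{\sigma_k}{x_k-z}-\frac{\sigma_k}{x_k-x_j}\Big)
  =(\tilde S-\beta_j)+i(S-S_j).
\end{equation*}
Since $t\Norm{\kappa_z}\sigma^2=S$, the first condition in \eqref{eq:kernelTest} says exactly that
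\begin{equation}\label{eq:test}
  \sum_jW_j(\beta_j-\tilde S)^2+\sum_jW_j(S-S_j)^2\leq S.
\end{equation}
The second condition is the same with $(S,W,\beta)$ replaced by $(W,S,\alpha)$. Also, since $S_jW_j=(r_jP_j)^2$,
\begin{equation}\label{eq:diagonal}
  \sum_jW_jS_j^2\leq4S\qquad\text{on }\Omega.
\end{equation}

\begin{lemma}\label{lem:D}
The functions $W\beta$ and $S\alpha$ are harmonic, and
\begin{equation}\label{eq:D}
  D:=W(\beta-\tilde S)=S(\tilde W-\alpha).
\end{equation}
Moreover, $\abs D\leq(SW)^{1/2}$ on $\C_+$, and $SW\leq9$ on $\Omega$.
\end{lemma}

\begin{proof}
Since $\Im(x_j-z)^{-2}=2P_jQ_j$, we have
\begin{equation*}
  W\beta=\Im\sum_j\Big(\frac{w_jh_j}{x_j-z}+\frac{\sigma_jw_j}{2(x_j-z)^2}\Big),\qquad
  S\alpha=\Im\sum_j\Big(\frac{\sigma_jh_j^*}{x_j-z}+\frac{\sigma_jw_j}{2(x_j-z)^2}\Big),
\end{equation*}
so both are harmonic. By \eqref{eq:fractions}, the two sums add up to
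\begin{equation*}
  \sum_{j,k}\frac{\sigma_kw_j}{(x_k-z)(x_j-z)}=(\tilde S+iS)(\tilde W+iW).
\end{equation*}
Hence $W\beta+S\alpha=\tilde SW+S\tilde W$, which is \eqref{eq:D}. The bound for $D=\sum_jW_j(\beta_j-\tilde S)$ follows from Cauchy--Schwarz and \eqref{eq:test}. Finally, by \eqref{eq:test} and \eqref{eq:diagonal}, on $\Omega$ we have
\begin{equation*}
  SW^{1/2}\leq\Big(\sum_jW_j(S-S_j)^2\Big)^{1/2}+\Big(\sum_jW_jS_j^2\Big)^{1/2}\leq3S^{1/2}.\qedhere
\end{equation*}
\end{proof}

\subsection{The main identity}

The following formula takes the place of the dyadic decomposition of the bilinear form.

\begin{lemma}\label{lem:identity}
On $\C_+$ we have
\begin{equation}\label{eq:identity}
\begin{split}
  \nabla\tilde F\cdot\nabla G+\tfrac12\Delta(abD)
  &=aW\,\nabla\beta\cdot\nabla b-bS\,\nabla\alpha\cdot\nabla a\\
  &\qquad+D\,\nabla a\cdot\nabla b+SW\,\nabla^\perp a\cdot\nabla b.
\end{split}
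\end{equation}
\end{lemma}

\begin{proof}
We have $\nabla\tilde F=\nabla^\perp(aS)=a\nabla\tilde S+S\nabla^\perp a$ and $\nabla G=b\nabla W+W\nabla b$. Since $\nabla^\perp a\cdot\nabla W=-\nabla a\cdot\nabla\tilde W$, it follows that
\begin{equation*}
  \nabla\tilde F\cdot\nabla G
  =ab\,\nabla\tilde S\cdot\nabla W+aW\,\nabla\tilde S\cdot\nabla b
  -bS\,\nabla\tilde W\cdot\nabla a+SW\,\nabla^\perp a\cdot\nabla b.
\end{equation*}
The harmonicity of $aS$, $bW$ and $W\beta$ gives
\begin{equation*}
  \tfrac12\Delta a=-\frac{\nabla S\cdot\nabla a}S,\qquad
  \tfrac12\Delta b=-\frac{\nabla W\cdot\nabla b}W,\qquad
  \tfrac12\Delta D=-\nabla\tilde S\cdot\nabla W.
\end{equation*}
So by the product rule,
\begin{equation*}
  \tfrac12\Delta(abD)
  =-ab\,\nabla\tilde S\cdot\nabla W+aW\,\nabla\Big(\frac DW\Big)\cdot\nabla b
  +bS\,\nabla\Big(\frac DS\Big)\cdot\nabla a+D\,\nabla a\cdot\nabla b.
\end{equation*}
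Add the two expansions, and use $D/W=\beta-\tilde S$ and $D/S=\tilde W-\alpha$.
\end{proof}

\subsection{The paraproduct terms}

If $u$ is harmonic and $p$ is smooth and positive, then direct differentiation gives
\begin{equation}\label{eq:quotient}
  \Delta(u^2/p)=2p\abs{\nabla(u/p)}^2-(u/p)^2\Delta p.
\end{equation}
In particular,
\begin{equation}\label{eq:squares}
  \Delta(F^2/S)=2S\abs{\nabla a}^2,\quad
  \Delta(G^2/W)=2W\abs{\nabla b}^2,\quad
  \Delta(W\beta^2)=2W\abs{\nabla\beta}^2.
\end{equation}
The next lemma is the Carleson condition for the first two terms on the right of \eqref{eq:identity}.

\begin{lemma}\label{lem:variance}
There are smooth functions $p$ and $q$ on $\Omega$ such that
\begin{equation*}
  S\leq p\leq4S,\quad\Delta p=-2W\abs{\nabla\beta}^2,\qquad
  W\leq q\leq4W,\quad\Delta q=-2S\abs{\nabla\alpha}^2.
\end{equation*}
\end{lemma}

\begin{proof}
Let
\begin{equation*}
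  p:=3S+\sum_jW_j(\beta_j-\beta)^2-\frac13\sum_jW_jS_j^2.
\end{equation*}
As $\beta$ is the weighted mean of the $\beta_j$, the first sum can only increase if $\beta$ is replaced by $\tilde S$. It is therefore at most $S$ by \eqref{eq:test}. With \eqref{eq:diagonal}, this gives $S\leq p\leq4S$ on $\Omega$. Next,
\begin{align*}
  p+W\beta^2&=3S+\sum_jW_j\big(\beta_j^2-\tfrac13S_j^2\big)\\
  &=3S+\Im\sum_jw_j\Big(\frac{h_j^2}{x_j-z}+\frac{h_j\sigma_j}{(x_j-z)^2}+\frac{\sigma_j^2}{3(x_j-z)^3}\Big)
\end{align*}
is harmonic, so the formula for $\Delta p$ follows from \eqref{eq:squares}. The construction of $q$ is symmetric.
\end{proof}

By \eqref{eq:quotient} and Lemma~\ref{lem:variance}, on $\Omega$ we have
\begin{equation}\label{eq:embedding}
  \Delta(F^2/p)\geq\tfrac18a^2W\abs{\nabla\beta}^2,\qquad
  \Delta(G^2/q)\geq\tfrac18b^2S\abs{\nabla\alpha}^2.
\end{equation}
We can now collect the estimates of this section.

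\begin{proposition}\label{prop:Psi}
There is a smooth function $\Psi$ on $\Omega$ such that
\begin{equation*}
  \nabla\tilde F\cdot\nabla G\leq\Delta\Psi,\qquad\abs\Psi\leq6\Phi.
\end{equation*}
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:D}, we have $\abs D+SW\leq4(SW)^{1/2}$ on $\Omega$. Hence the right side of \eqref{eq:identity} is at most
\begin{equation*}
  \tfrac12\big(a^2W\abs{\nabla\beta}^2+b^2S\abs{\nabla\alpha}^2\big)
  +\tfrac52\big(S\abs{\nabla a}^2+W\abs{\nabla b}^2\big).
\end{equation*}
By \eqref{eq:squares} and \eqref{eq:embedding}, the differential inequality holds for
\begin{equation*}
  \Psi:=4\Big(\frac{F^2}p+\frac{G^2}q\Big)+\frac54\Phi-\frac12abD.
\end{equation*}
The size bound follows from $p\geq S$, $q\geq W$ and $\abs{abD}\leq\abs{ab}(SW)^{1/2}\leq\frac12\Phi$.
\end{proof}

\section{Common point masses and tangent discs}

The complement of $\Omega$ in $\C_+$ is covered by the sets
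\begin{equation*}
  U_k:=\{z\in\C_+:r_kP_k(z)>1\}.
\end{equation*}
Here $U_k$ is the open disc of diameter $r_k$ tangent to $\R$ at $x_k$, and is empty if $r_k=0$. This section estimates the contribution of these discs.

\subsection{Disjointness of the discs}

Let $d_{kj}:=\abs{x_k-x_j}$. As $z\to x_k$, the vector $(x_k-z)\kappa_z$ tends to the $k$th coordinate vector. Thus \eqref{eq:kernelTest} implies that
\begin{equation}\label{eq:atom}
  \sigma_k\sum_{j:j\neq k}\frac{w_j}{d_{kj}^2}\leq1,\qquad
  w_k\sum_{j:j\neq k}\frac{\sigma_j}{d_{kj}^2}\leq1.
\end{equation}
In particular, $r_kr_j=(\sigma_kw_j)^{1/2}(w_k\sigma_j)^{1/2}\leq d_{kj}^2$ for $j\neq k$. The squared distance between the centres of $U_k$ and $U_j$ is therefore
\begin{equation*}
  d_{kj}^2+\tfrac14(r_k-r_j)^2\geq\tfrac14(r_k+r_j)^2,
\end{equation*}
so the discs $U_k$ are pairwise disjoint.

\subsection{A positive matrix}

The interaction of the disc $U_k$ with the other points will be measured by
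\begin{equation*}
  E_{kj}:=\frac{r_k}{d_{kj}(d_{kj}+r_k)}\quad(j\neq k),\qquad E_{kk}:=0.
\end{equation*}

\begin{lemma}\label{lem:positive}
Let $X_k:=\sum_jE_{kj}\abs{f_j}\sigma_j$ and $Y_k:=\sum_jE_{kj}\abs{g_j}w_j$. Then
\begin{equation*}
  \Norm Xw\leq9\Norm f\sigma,\qquad\Norm Y\sigma\leq9\Norm gw.
\end{equation*}
\end{lemma}

\begin{proof}
Let $N<\infty$ be the least constant such that
\begin{equation*}
  \sum_{k,j}E_{kj}u_k\sigma_kv_jw_j\leq N\Norm u\sigma\Norm vw
\end{equation*}
for all nonnegative vectors $u$ and $v$. By duality and symmetry, it suffices to show that $N\leq9$. Note that $N^2$ is the supremum, over $u\geq0$ with $\Norm u\sigma=1$, of
\begin{equation*}
  \sum_jw_j\Big(\sum_kE_{kj}u_k\sigma_k\Big)^2
  =\sum_{k,l}u_k\sigma_ku_l\sigma_l\sum_{j:j\neq k,l}E_{kj}E_{lj}w_j.
\end{equation*}
The terms with $k=l$ contribute at most $1$, by $E_{kj}\leq1/d_{kj}$ and \eqref{eq:atom}. In the other terms we may assume that $d_{lj}\leq d_{kj}$, at the cost of a factor $2$. Then $d_{kl}\leq2d_{kj}$, and hence $E_{kj}\leq4E_{kl}$. Moreover, $\sigma_l\sum_jE_{lj}w_j\leq r_l$, by $E_{lj}\leq r_l/d_{lj}^2$ and \eqref{eq:atom}. So these terms contribute at most
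\begin{equation*}
  8\sum_{k,l}E_{kl}u_k\sigma_ku_lr_l=8\sum_{k,l}E_{kl}u_k\sigma_kv_lw_l,
\end{equation*}
where $v_l:=u_l(\sigma_l/w_l)^{1/2}$ if $w_l>0$, and $v_l:=0$ otherwise. Since $\Norm vw\leq1$, we conclude that $N^2\leq1+8N$, and so $N\leq9$.
\end{proof}

\subsection{Integrals over the discs}

\begin{lemma}\label{lem:integrals}
For all $k$ and all $j\neq k$, we have
\begin{equation*}
  \int_{U_k\cap\Omega}P_k\frac{\ud m}t\lesssim1,\qquad
  \int_{U_k}P_kP_j\frac{\ud m}t\lesssim E_{kj},\qquad
  \int_{U_k}P_j^2\frac{\ud m}t\lesssim r_kE_{kj}^2.
\end{equation*}
\end{lemma}

\begin{proof}
We may assume that $r:=r_k>0$. Put $d:=x_k-x_j$ and change variables to $\zeta=\xi+i\eta:=1/(x_k-z)$. Then $U_k$ becomes the half-plane $\eta>1/r$, and
\begin{equation*}
  P_k=\eta,\qquad P_j=\frac\eta{\abs{d\zeta-1}^2}\leq\frac{P_k}{d^2\eta^2},\qquad
  \frac{\ud m(z)}t=\frac{\ud\xi\ud\eta}{\eta\abs\zeta^2}.
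\end{equation*}
On $\Omega$ we have $\eta<2/r$, so the first integral is at most $\int_{1/r}^{2/r}\pi\eta^{-1}\ud\eta=\pi\log2$. By the semigroup property of the Poisson kernel,
\begin{equation*}
  \int_\R\frac{P_kP_j}{\eta\abs\zeta^2}\ud\xi
  =\frac1{d^2\eta}\int_\R\frac\eta{\abs\zeta^2}\,\frac\eta{\abs{\zeta-1/d}^2}\ud\xi
  =\frac{2\pi}{1+4d^2\eta^2}\lesssim\frac1{(1+\abs d\eta)^2}.
\end{equation*}
Up to a constant, the second and third integrals are thus bounded by
\begin{equation*}
  \int_{1/r}^\infty\frac{\ud\eta}{(1+\abs d\eta)^2}=E_{kj},\qquad
  \int_{1/r}^\infty\frac{\ud\eta}{d^2\eta^2(1+\abs d\eta)^2}
  \leq\frac r{d^2(1+\abs d/r)^2}=rE_{kj}^2.\qedhere
\end{equation*}
\end{proof}

\begin{proposition}\label{prop:discs}
We have
\begin{equation*}
  \sum_k\int_{U_k}\abs{\nabla\tilde F\cdot\nabla G}\,t\ud m
  +\sum_k\int_{U_k\cap\Omega}\Phi\frac{\ud m}t
  \lesssim\Norm f\sigma^2+\Norm gw^2.
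\end{equation*}
\end{proposition}

\begin{proof}
Fix $k$ with $r_k>0$, and put $F^\circ:=\sum_{j\neq k}\abs{f_j}S_j$ and $G^\circ:=\sum_{j\neq k}\abs{g_j}W_j$. By Minkowski's inequality and Lemma~\ref{lem:integrals},
\begin{equation}\label{eq:others}
  \int_{U_k}(F^\circ)^2\frac{\ud m}t\lesssim r_kX_k^2,\qquad
  \int_{U_k}(G^\circ)^2\frac{\ud m}t\lesssim r_kY_k^2.
\end{equation}
Since $\nabla Q_k\cdot\nabla P_k=0$, we have
\begin{equation*}
  t^2\abs{\nabla\tilde F\cdot\nabla G}\leq\abs{f_k}S_kG^\circ+\abs{g_k}W_kF^\circ+F^\circ G^\circ.
\end{equation*}
Lemma~\ref{lem:integrals} and \eqref{eq:others} then give
\begin{align*}
  \int_{U_k}\abs{\nabla\tilde F\cdot\nabla G}\,t\ud m
  &\lesssim\sigma_k\abs{f_k}Y_k+w_k\abs{g_k}X_k+r_kX_kY_k\\
  &\leq\sigma_kf_k^2+w_kg_k^2+w_kX_k^2+\sigma_kY_k^2.
\end{align*}
On $U_k$ we have $S\geq S_k\geq\sigma_k/r_k$, and so $F^2/S\leq2f_k^2S_k+2(r_k/\sigma_k)(F^\circ)^2$. Using Lemma~\ref{lem:integrals} and \eqref{eq:others} again, we get
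\begin{equation*}
  \int_{U_k\cap\Omega}\frac{F^2}S\frac{\ud m}t
  \lesssim\sigma_kf_k^2+\frac{r_k^2}{\sigma_k}X_k^2=\sigma_kf_k^2+w_kX_k^2,
\end{equation*}
and symmetrically for $G^2/W$. Sum over $k$ and apply Lemma~\ref{lem:positive}.
\end{proof}

\section{Green's formula}

It remains to integrate the inequality of Proposition~\ref{prop:Psi}. Fix a smooth function $\phi:[0,\infty)\to[0,1]$ that equals $1$ on $[0,1]$ and $0$ on $[\frac32,\infty)$. For $\epsilon>0$, put
\begin{equation*}
  \chi:=\prod_k\phi(r_kP_k),\qquad
  \psi_\epsilon:=t\,\chi\,\phi(\epsilon/t)\,\phi(\epsilon\abs z).
\end{equation*}
Then $\psi_\epsilon$ is nonnegative, smooth and compactly supported in $\Omega$.

The $k$th factor of $\chi$ is identically $1$ outside $U_k$, and these discs are disjoint. Also, $r_kP_k$ is harmonic, and its gradient has length at most $2/t$ on $\Omega$. Consequently, for $\theta=\chi$, $\theta=\phi(\epsilon/t)$ and $\theta=\phi(\epsilon\abs z)$, the quantity $\abs{\nabla\theta}+t\abs{\Delta\theta}$ is bounded by a constant times
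\begin{equation*}
  \frac1t\sum_k1_{U_k\cap\Omega},\qquad
  \frac1\epsilon1_{(0,\epsilon)}(t),\qquad
  \epsilon1_{(0,2/\epsilon)}(t),
\end{equation*}
respectively. Each of these three functions is at most $2/t$, so the product rule gives
\begin{equation*}
  \abs{\Delta\psi_\epsilon}\lesssim\frac1t\sum_k1_{U_k\cap\Omega}+\lambda_\epsilon(t),\qquad
  \lambda_\epsilon:=\frac1\epsilon1_{(0,\epsilon)}+\epsilon1_{(0,2/\epsilon)}.
\end{equation*}
Note that $\int_0^\infty\lambda_\epsilon(t)\ud t=3$. By Proposition~\ref{prop:Psi} and Green's formula,
\begin{align*}
  \int_{\C_+}\psi_\epsilon\,\nabla\tilde F\cdot\nabla G\ud m
  &\leq\int_\Omega\psi_\epsilon\,\Delta\Psi\ud m=\int_\Omega\Psi\,\Delta\psi_\epsilon\ud m\\
  &\lesssim\sum_k\int_{U_k\cap\Omega}\Phi\frac{\ud m}t+\int_{\C_+}\Phi\,\lambda_\epsilon(t)\ud m
  \lesssim\Norm f\sigma^2+\Norm gw^2,
\end{align*}
where the last step uses Proposition~\ref{prop:discs} and \eqref{eq:lines}.

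Letting $\epsilon\to0$, we may replace $\psi_\epsilon$ by $t\chi$ on the left, by the absolute convergence in Lemma~\ref{lem:LP}. Since $0\leq1-\chi\leq\sum_k1_{U_k}$, the corresponding integral with $t(1-\chi)$ is bounded by Proposition~\ref{prop:discs}. Adding the two parts, we obtain
\begin{equation*}
  -\frac\pi2T(f,g)=\int_{\C_+}\nabla\tilde F\cdot\nabla G\;t\ud m\lesssim\Norm f\sigma^2+\Norm gw^2.
\end{equation*}
Apply this to $(\pm\tau f,\tau^{-1}g)$ and optimize over $\tau>0$ to get $\abs{T(f,g)}\lesssim\Norm f\sigma\Norm gw$. This proves Theorem~\ref{thm:matrix}. By Proposition~\ref{prop:reduction}, it also proves \eqref{eq:goal}, and hence Theorem~\ref{thm:main}.\qed

\end{document}
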